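\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\renewcommand\SS{\mathbb{S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\pd}{\partial}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\Imag{Im}
\DeclareMathOperator\dist{dist}
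\DeclareMathOperator\Sym{Sym}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Dislocations of macroscopic size]{Dislocations of macroscopic size in typical\\ Coulomb eigenfunctions and random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical highly excited eigenfunction of the Coulomb Hamiltonian has nodal lines whose diameter is comparable to that of the atom, and that its nodal set contains every finite link with positive density. We also obtain macroscopic nodal lines for Berry's monochromatic random wave in $\RR^3$, where they had been observed numerically. For random waves with Gaussian spectrum we show in addition that the long lines are knotted.
\end{abstract}

\maketitle

\section{Introduction}

The zeros of a complex wavefunction in three dimensions generically form curves, around which the phase turns by~$2\pi$. These curves are the {\em dislocations}\/ of Nye and Berry~\cite{NB}, also known as vortex lines. Berry~\cite{Be01} found states of the hydrogen atom whose dislocations are torus knots, and went on to speculate about the zeros of general eigenfunctions. Enciso, Hartley and Peralta-Salas proved that every finite link appears in the nodal set of some eigenfunction, first for the harmonic oscillator~\cite{JEMS} and then for the Coulomb potential~\cite{EHP}. These states are specially designed and their links are microscopic: at the $n$-th Coulomb level they have diameter of order~1, while the atom has radius~$2n^2$.

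Simulations of typical states give a very different picture. In the random wave model~\cite{BD}, most of the vortex length lies on lines that cross the whole sample~\cite{OH}, as it does in the Vachaspati--Vilenkin model of cosmic strings~\cite{VV} (see~\cite{NC} for a field-theoretic account). Taylor and Dennis~\cite{TD} observed that the dislocations of random eigenfunctions can extend over the entire wavefunction and that the long ones are knotted. They contrasted these with the small knots of~\cite{JEMS,EHP}, and conjectured that almost every highly excited eigenfunction contains a knot.

The rigorous theory concerns local quantities, such as the nodal length~\cite{DEL} and the number of small components~\cite{NS,CS}. As far as we know, the existence of long dislocations has not been proved either for typical Coulomb eigenfunctions or for random waves in~$\RR^3$. The percolation theory of real Gaussian fields~\cite{BG,DRRV,MRV} rests on the monotonicity of the sets $\{f>0\}$, which has no counterpart in codimension two. A second difficulty is that the correlations of random eigenfunctions oscillate and decay only as the inverse of the distance. In this paper we prove that macroscopic dislocations are indeed typical.

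We consider the eigenspace $\cE_n$ of the complex-valued functions $\psi\in H^1(\RR^3)$ with
\begin{equation}\label{E.hyd}
\bigg(\De+\frac2{|x|}-\frac1{n^2}\bigg)\psi=0\,,
\end{equation}
which has dimension~$n^2$. The {\em random eigenfunction}~$\psi_n$ is the linear combination of an $L^2$-orthonormal basis of~$\cE_n$ with independent standard complex Gaussian coefficients. Thus $\psi_n/\|\psi_n\|_{L^2}$ is uniformly distributed on the unit sphere of~$\cE_n$. The classically allowed region is the ball $|x|<2n^2$, and in its bulk the wavelength is of order~$n$.

Cubes will always be closed, with edges parallel to the axes. For a continuous function~$u$ on a cube~$Q$, we denote by $\cD(u,Q)$ the largest diameter of a connected component of $u^{-1}(0)\cap Q$ (zero if there is none). We write $O(n^{-\infty})$ for a quantity bounded by $C_Nn^{-N}$ for every~$N$. Our main result is the following:

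\begin{theorem}\label{T.main}
Let $Q$ be any cube contained in $\{0<|x|<2\}$. There is a constant $c=c(Q)>0$ such that, uniformly in $\ep>0$,
\[
\PP\big(\cD(\psi_n,n^2Q)\geq\ep n^2\big)\geq1-2e^{-c/\ep^2}-O(n^{-\infty})\,.
\]
\end{theorem}

For large~$n$, the real and imaginary parts of $\psi_n$ almost surely vanish transversally in~$n^2Q$, so these components are true dislocations. The estimate is strong enough to control whole eigenbases. If an orthonormal basis of each $\cE_n$ is drawn from the Haar measure, the Borel--Cantelli lemma shows that, almost surely, for all large~$n$ {\em every}\/ element of the basis has a dislocation of diameter at least $c'n^2/\sqrt{\log n}$.

At the scale of the wavelength, we prove the conjecture of Taylor and Dennis for hydrogen. The links of~\cite{EHP} turn out to be present in almost all eigenfunctions:

\begin{theorem}\label{T.links}
Let $Q$ be as above and let $L$ be a finite link. There is $c=c(Q,L)>0$ such that, with probability tending to~$1$ as $n\to\infty$, the cube $n^2Q$ contains at least $cn^3$ disjoint balls, each containing a union of connected components of $\psi_n^{-1}(0)$ that is the image of~$L$ under a diffeomorphism of~$\RR^3$.
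\end{theorem}

The mechanism behind Theorem~\ref{T.main} is not specific to hydrogen. All Gaussian fields in this paper are complex-valued, centered and invariant in law under multiplication by~$e^{i\te}$. Berry's monochromatic wave~$F$ and the wave with Gaussian spectrum~$G$ (also called the Bargmann--Fock field) are the Gaussian fields on $\RR^3$ with
\[
\EE\, F(x)\overline{F(y)}=\frac{\sin|x-y|}{|x-y|}\,,\qquad \EE\, G(x)\overline{G(y)}=e^{-|x-y|^2/2}\,.
\]
We denote by $B(x,r)$ the open ball of center~$x$ and radius~$r$, and set $B_r:=B(0,r)$.

\begin{theorem}\label{T.Berry}
There is $c>0$ such that, uniformly in $\ep>0$,
\[
\PP\big(\cD(F,[0,R]^3)\geq\ep R\big)\geq1-2e^{-c/\ep^2}-O(R^{-\infty})\,.
\]
Moreover, for all $1\leq r<R$, a nodal arc of~$F$ joins $B_r$ to $\pd B_R$ with probability at least $c(r/R)^2$. The same statements hold for~$G$.
\end{theorem}

For $G$ we can also show that the long lines are knotted. Given a knot type~$K$, a {\em $K$-ball}\/ of a function is a smoothly embedded closed ball that meets its zero set in a single properly embedded arc, knotted as~$K$. A closed dislocation that meets a $K$-ball has $K$ as a connected summand.

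\begin{theorem}\label{T.knots}
For any knot type $K$, the probability that some nodal arc of~$G$ joins $B_1$ to $\pd B_R$ without meeting a $K$-ball of diameter less than~$1$ is $O(R^{-\infty})$.
\end{theorem}

By Theorem~\ref{T.Berry}, this bound persists after conditioning on the existence of an arc from $B_1$ to~$\pd B_R$. It is therefore an analog for waves of the Frisch--Wasserman--Delbr\"uck conjecture on polymers, which was proved for lattice polygons in~\cite{SW,Pi}. A union bound also shows that, for fixed $a,\ep>0$ and with probability $1-O(R^{-\infty})$, every nodal arc of~$G$ of diameter $\ep R$ in $[0,R]^3$ meets at least $R^{1-a}$ disjoint $K$-balls. Two features of the numerical picture are not proved here: that $F$ or~$G$ has unbounded dislocations, and that the macroscopic dislocations of $\psi_n$ and~$F$ are themselves knotted.

The idea of the proof of Theorem~\ref{T.main} is as follows. We write $\psi_n$ as a sum of independent wave packets, each concentrated near a Kepler ellipse. Changing the signs of some packets does not change the law of~$\psi_n$. Suppose that all the dislocations were small for every choice of signs. A small dislocation can be divided out by a function that equals~1 away from it, so each signed sum would produce a function without zeros, which has a global phase. Now change the signs one at a time. Each step leaves the phase as it was outside a thin tube, and thin tubes do not disconnect space. This prevents the phase from advancing by~$\pi$, which it must do once all the signs have been changed. Hence some signed sum has a large dislocation. Only a bounded number of sign patterns are involved, so this happens with probability bounded below. The probability is then brought close to~1 by using that an ellipse visits only $O(m)$ out of $m^3$ congruent cubes.

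The closest earlier result we know of is due to Sheffield and Yadin~\cite{SY}. They used a topological argument to show that, in a lattice model with independent colors, long tricolor paths occur for some values of the parameters. Our argument works at a prescribed law and needs no independence in physical space. Theorem~\ref{T.links} follows the method of Nazarov and Sodin~\cite{NS}, which was applied to knots in random Beltrami fields in~\cite{EPR}. Theorem~\ref{T.knots} is a pattern theorem in the spirit of Kesten~\cite{Ke}.

The paper is organized as follows. In Section~\ref{S.largen} we compute the local limit of~$\psi_n$ and decompose it into wave packets. Section~\ref{S.top} contains the topological result on signed sums, which we turn into a criterion for Gaussian fields in Section~\ref{S.crit}. Theorems~\ref{T.main}--\ref{T.Berry} are proved in Section~\ref{S.main}, and Theorem~\ref{T.knots} in Section~\ref{S.knots}.

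\section{Local limits and wave packets for Coulomb eigenfunctions}
\label{S.largen}

In this section we describe $\psi_n$ for large~$n$, both at the scale of the wavelength and at the scale of the atom. We fix a cube $Q\subset\{0<|x|<2\}$.

We will use the Kustaanheimo--Stiefel transformation~\cite{KS}. Identify $\RR^4$ with $\CC^2$, let $\varrho_s$ be the rotation $z\mapsto e^{is}z$, and consider the Hopf map
\[
X(z):=\big(2\Real z_1\bar z_2,\,2\Imag z_1\bar z_2,\,|z_1|^2-|z_2|^2\big)\,.
\]
It satisfies $|X(z)|=|z|^2$ and $\De(f\circ X)=4|z|^2(\De f)\circ X$. For $\psi\in\cE_n$, the function $\Psi(z):=\psi(n^2X(z))$ is a polynomial times $e^{-n|z|^2}$, and \eqref{E.hyd} becomes
\[
(-\De+4n^2|z|^2)\Psi=8n^2\Psi\,.
\]
Hence $\Psi$ lies in the space $\cF_n$ of $\varrho_s$-invariant states with $2n-2$ quanta of the four-dimensional oscillator of frequency~$2n$.

Let us identify $L^2(\RR^4)$ with the symmetric Fock space over $\RR^4\otimes\CC$ in the usual way~\cite{Fo}. If $W_\pm\subset\RR^4\otimes\CC$ are the planes on which $\varrho_s$ acts as $e^{\pm is}$, then
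\[
\cF_n=\Sym^{n-1}W_+\otimes\Sym^{n-1}W_-\,.
\]
This space has dimension $n^2$, so $\psi\mapsto\Psi$ is a bijection. It is a multiple of a unitary map, because $\|\Psi\|_{L^2}^2$ is a constant times $\int|\psi|^2/|x|$, which equals $n^{-2}\int|\psi|^2$ by the virial theorem. We can therefore choose a constant $c_n>0$ so that the field
\[
u_n(x):=c_n\,\psi_n(n^2x)
\]
has covariance
\begin{equation}\label{E.cov}
\EE\, u_n(X(z))\overline{u_n(X(z'))}=\Big(\frac\pi{2n}\Big)^2\,\Pi_n(z,z')\,,
\end{equation}
where $\Pi_n$ is the kernel of the orthogonal projector onto~$\cF_n$.

\begin{proposition}\label{P.local}
Let $\ka(x):=(2/|x|-1)^{1/2}$. For any sequence $x_n\in Q$, the covariance of the field
\[
U_{n,x_n}(\xi):=\Big(\frac{2\pi}{\ka(x_n)}\Big)^{1/2}\,u_n\Big(x_n+\frac\xi{n\ka(x_n)}\Big)
\]
converges to that of $F$ in $C^\infty_{\rm loc}$. In particular, $U_{n,x_n}\to F$ in law in $C^1_{\rm loc}(\RR^3)$.
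\end{proposition}

\begin{proof}
We first compute the covariance; closed formulas of this kind are known~\cite{Bl}. Let $x=X(z)$, $y=X(z')$ and
\[
a:=n(|x|+|y|+|x-y|)\,,\qquad b:=n(|x|+|y|-|x-y|)\,.
\]
Then $a+b=2n(|z|^2+|z'|^2)$ and $\sqrt{ab}=2n|z_1\bar z_1'+z_2\bar z_2'|$. Averaging Mehler's formula over the rotations~$\varrho_s$, we find that \eqref{E.cov} is the coefficient of $t^{n-1}$ in
\[
\frac1{(1-t)^2}\exp\Big(-\frac{(1+t)(a+b)}{2(1-t)}\Big)\,I_0\Big(\frac{2\sqrt{abt}}{1-t}\Big)\,.
\]
By the Hille--Hardy formula~\cite[Theorem 5.1]{Sz}, this coefficient is
\[
\Lambda_n(a,b):=e^{-(a+b)/2}\sum_{j=0}^{n-1}L_j(a)L_j(b)\,,
\]
where $L_j$ are the Laguerre polynomials. This is the kernel of the Laguerre unitary ensemble, whose bulk limit is (see e.g.~\cite{Va})
\[
\lim_{n\to\infty}\Lambda_n(4ns+\al,4ns+\beta)=\frac{\sin\big(\frac12(1/s-1)^{1/2}(\al-\beta)\big)}{\pi(\al-\beta)}\,,
\]
uniformly for bounded $\al,\beta$ and for $s$ in compact subsets of $(0,1)$. Taking $s=|x_n|/2$, we see that the covariance of $U_{n,x_n}$ converges locally uniformly to that of~$F$. Now $U_{n,x_n}$ solves an equation $(\De+V_n)U=0$ with $V_n\to1$ in $C^\infty_{\rm loc}$, so elliptic estimates give the convergence of all the derivatives of the covariance. For Gaussian fields this implies convergence in law in~$C^1_{\rm loc}$.
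\end{proof}

Eigenfunctions concentrated on Kepler orbits have been studied in~\cite{TV,Lo}, among other works. We need a pointwise version that is uniform over all orbits. By an {\em ellipse}\/ we mean a possibly degenerate curve $t\mapsto A_0+A_1\cos t+A_2\sin t$ with $A_i\in\RR^3$.

\begin{proposition}\label{P.packets}
The field $u_n$ has the law of a finite sum of independent Gaussian fields $u_{n,j}$, smooth on~$Q$, for which there are ellipses $\Ga_{n,j}$ with
\[
\sup_{x\in Q}\ \sum_{j:\ \dist(x,\Ga_{n,j})>n^{-1/3}}\EE|u_{n,j}(x)|^2=O(n^{-\infty})\,.
\]
\end{proposition}

\begin{proof}
Let $\Si\cong\SS^3\times\SS^3$ be the set of vectors $\zeta=\zeta_++\zeta_-$ with $\zeta_\pm\in W_\pm$ and $|\zeta_\pm|=1$, endowed with the uniform probability measure. Consider the unit vectors
\[
e_\zeta:=\zeta_+^{\otimes(n-1)}\otimes\zeta_-^{\otimes(n-1)}\in\cF_n\,.
\]
Since $U(2)\times U(2)$ acts irreducibly on $\cF_n$, Schur's lemma gives
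\begin{equation}\label{E.Schur}
\Pi_n(z,z')=n^2\int_\Si e_\zeta(z)\overline{e_\zeta(z')}\,d\zeta\,.
\end{equation}

To estimate $e_\zeta$, write $\zeta=q+ip$ with $q,p\in\RR^4$ and take the coherent state
\[
\vp_\zeta(z):=\frac{2n}\pi\exp\big(-n|z-q|^2+2in\,p\cdot(z-q/2)\big)\,.
\]
In Fock space it is $e^{-n}\sum_j(\sqrt n\,\zeta)^{\otimes j}/\sqrt{j!}$, so
\[
\Pi_n\vp_\zeta=\frac{e^{-n}n^{n-1}}{(n-1)!}\,e_\zeta\,,
\]
and the coefficient is of order $n^{-1/2}$. On the other hand, $\Pi_n$ is obtained by averaging the oscillator group and the rotations against a character. Thus $\Pi_n\vp_\zeta$ is an average of unimodular multiples of coherent states centered on the set
\[
O_\zeta:=\{\varrho_s(q\cos t+p\sin t):s,t\in\RR\}\subset\{|z|^2\leq2\}\,.
\]
It follows that $|e_\zeta(z)|\leq Cn^{3/2}\exp(-n\dist(z,O_\zeta)^2)$. The map $X$ is quadratic and $\varrho_s$-invariant, so $\Ga_\zeta:=X(O_\zeta)$ is an ellipse. It is also $\sqrt8$-Lipschitz on $\{|z|^2\leq2\}$, whence
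\begin{equation}\label{E.tail}
|e_\zeta(z)|\leq Cn^{3/2}\exp\big(-\tfrac n8\dist(x,\Ga_\zeta)^2\big)\qquad\text{if }x=X(z)\in Q\,.
\end{equation}

Partition $\Si$ into finitely many Borel sets $\Si_j$, so small that all the curves $\Ga_\zeta$ with $\zeta\in\Si_j$ lie within distance $\frac12n^{-1/3}$ of one ellipse~$\Ga_{n,j}$. Let $u_{n,j}\circ X$ be independent Gaussian vectors in $\cF_n$ with covariances $\frac{\pi^2}4\int_{\Si_j}e_\zeta(z)\overline{e_\zeta(z')}\,d\zeta$. By \eqref{E.cov} and~\eqref{E.Schur}, $\sum_ju_{n,j}$ has the law of~$u_n$. By~\eqref{E.tail}, the sum in the statement is at most $Cn^3\exp(-n^{1/3}/16)$.
\end{proof}

\section{A topological theorem for signed sums}
\label{S.top}

The results of this section are deterministic. Call a subset of $\RR^3$ a {\em tame curve}\/ if it is a union of at most six arcs, along each of which the three coordinates are weakly monotone. Points, straight lines and ellipses are tame, and the class is invariant under translations and dilations. A monotone arc meets at most $3l$ of the half-open unit cells of an $l\times l\times l$ block. Hence there is an absolute constant $C_0$ such that, for any tame curve~$\Ga$ and any cube $Q$ of side at most~$l$, with $l\geq1$,
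\begin{equation}\label{E.count}
\#\{x\in\ZZ^3\cap Q:\dist(x,\Ga)\leq6\}\leq C_0\,l\,.
\end{equation}
We fix an integer $l>6C_0$ and set
\[
k:=l+7\,,\qquad Q_0:=[0,k]^3\,,\qquad Q_1:=[4,k-4]^3\,.
\]
Given functions $u_1,\dots,u_M$ and $\si\in\{\pm1\}^M$, we write $u_\si:=\sum_j\si_ju_j$.

The first step is to show that a small dislocation can be divided out locally. This fails in the plane, where a point vortex is detected at any distance.

\begin{lemma}\label{L.factor}
Let $V\subset\RR^3$ be a nonempty open set of diameter less than~$1$, and let $f:V\to\CC$ be a continuous function with compact zero set~$Z$. Then $f=aw$ on~$V$, where $a:V\to\CC\backslash\{0\}$ and $w:\RR^3\to\CC$ are continuous, $w^{-1}(0)=Z$, and $w(x)=1$ whenever $\dist(x,V)\geq2$.
\end{lemma}

\begin{proof}
Glue the trivial complex line bundles over $V$ and $\RR^3\backslash Z$ using $f$ as the transition function. The resulting bundle over $\RR^3$ is trivial. So there are continuous functions without zeros, $a$ on~$V$ and $b$ on $\RR^3\backslash Z$, with $f=ab$ on $V\backslash Z$. Setting $b=0$ on~$Z$ extends $b$ continuously to~$\RR^3$. Take $x_0\in V$. The set $\{|x-x_0|>1\}$ is simply connected and disjoint from~$Z$, so on it $b=e^g$ with $g$ continuous. Let $\chi$ be a continuous function equal to~0 for $|x-x_0|\leq\frac32$ and to~1 for $|x-x_0|\geq2$. Then $w:=be^{-\chi g}$ has the required properties.
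\end{proof}

The next lemma is the core of the argument. Its hypothesis involves pairwise intersecting connected sets, like the brambles of graph theory~\cite{ST}.

\begin{lemma}\label{L.signs}
Let $\Om_1,\dots,\Om_M$ be nonempty connected subsets of~$Q_1$, any two of which intersect. Let $u_j:Q_0\to\CC$ be continuous functions such that $u_j(x)=0$ whenever $\dist(x,\Om_j)\leq4$. Then $\cD(u_\si,Q_0)\geq1$ for some~$\si$.
\end{lemma}

\begin{proof}
Suppose that $\cD(u_\si,Q_0)<1$ for all $\si$. Then there is $\de>0$ such that, for all~$\si$, the components of $\{x\in Q_0:|u_\si(x)|<\de\}$ have diameter less than~1. Indeed, otherwise a Hausdorff limit as $\de\to0$ would give a connected set of zeros of diameter at least~1.

For each pair $(V,f)$ as in Lemma~\ref{L.factor}, fix a factorization $f=a[V,f]\,w[V,f]$. As $f\neq-f$, we can do this so that
\[
a[V,-f]=-a[V,f]\,,\qquad w[V,-f]=w[V,f]\,.
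\]
Consider the components $V$ of $\{|u_\si|<\de\}$ that contain a zero of~$u_\si$ and do not meet~$\pd Q_0$. They are open, there are finitely many of them, and the zero set of $u_\si$ in each is compact. They cover the zeros of $u_\si$ in~$Q_1$. On $Q_1$ we define
\[
v_\si:=u_\si\Big/\prod_Vw[V,u_\si|_V]\,,
\]
where on each $V$ the quotient $u_\si/w[V,u_\si|_V]$ is understood as $a[V,u_\si|_V]$. The function $v_\si$ is continuous and has no zeros, and
\begin{equation}\label{E.odd}
v_{-\si}=-v_\si\,.
\end{equation}

The value $v_\si(x)$ depends only on $u_\si(x)$ and on the pairs $(V,u_\si|_V)$ with $\dist(x,V)<2$. These sets $V$ lie in $B(x,3)$, so $v_\si(x)$ is determined by the restriction of $u_\si$ to $B(x,4)$. If $\si^j$ denotes the vector obtained from $\si$ by changing the $j$-th sign, we infer that
\[
v_{\si^j}=v_\si\qquad\text{on }\Om_j\,.
\]

Write $v_\si=e^{g_\si}$ with $g_\si$ continuous on $Q_1$. Since $\Om_j$ is connected, $g_{\si^j}-g_\si$ is equal on $\Om_j$ to a constant $c(\si,\si^j)\in2\pi i\ZZ$. This defines an antisymmetric function on the oriented edges of the $M$-dimensional cube. Its sum around a square face with directions $i,j$ is zero, as one sees by evaluating at a point of $\Om_i\cap\Om_j$. The square faces generate all the cycles of the cube, so $c(\si,\si^j)=c_{\si^j}-c_\si$ for some constants $c_\si\in2\pi i\ZZ$. Replacing $g_\si$ by $g_\si-c_\si$, we can assume that
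\begin{equation}\label{E.equal}
g_{\si^j}=g_\si\quad\text{on }\Om_j\,,\qquad\text{for all }\si\text{ and }j\,.
\end{equation}

By \eqref{E.odd}, the function $h_\si:=g_{-\si}-g_\si$ is constant on~$Q_1$, and it is an odd multiple of~$\pi i$. Evaluating on $\Om_j$ and using \eqref{E.equal} for $\si$ and $-\si$, we get $h_{\si^j}=h_\si$. Hence $h_\si$ does not depend on~$\si$. But $h_{-\si}=-h_\si$, so $h_\si=0$, which is a contradiction.
\end{proof}

We can now prove the result we are after. The fact that $p$ does not depend on~$M$ is essential.

\begin{theorem}\label{T.top}
There is an absolute constant $p>0$ with the following property. If $u_1,\dots,u_M$ are continuous complex functions on~$Q_0$, each supported within distance~$1$ of a tame curve, then $\cD(u_\si,Q_0)\geq1$ for at least $p\,2^M$ vectors $\si\in\{\pm1\}^M$.
\end{theorem}

\begin{proof}
Join each ordered pair of the $l^3$ points of $\ZZ^3\cap Q_1$ by the lattice path that adjusts the first coordinate, then the second and then the third. A given lattice point lies on at most $3l^4$ of these $l^6$ paths. Let $\Ga_j$ be the curve associated with~$u_j$. By~\eqref{E.count}, at most $3C_0l^5<l^6/2$ paths contain a lattice point within distance~6 of~$\Ga_j$. So there is a lattice point that is joined to more than $l^3/2$ lattice points by the remaining paths. Let $\Om_j$ be the union of the paths that realize these connections.

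The set $\Om_j$ is connected and lies at distance greater than~5 from~$\Ga_j$, so $u_j$ vanishes within distance~4 of it. Any two of these sets intersect, since each contains more than half of the lattice points.

The number of possible sets $\Om_j$ is bounded by an absolute constant~$M_0$. Group together the indices that have the same set, and let $H\subset\{\pm1\}^M$ be the subgroup of the vectors that are constant on each group. Given~$\si$, apply Lemma~\ref{L.signs} to the sums of the functions $\si_ju_j$ over each group. This shows that the coset $\si H$ contains a vector $\si'$ with $\cD(u_{\si'},Q_0)\geq1$. The theorem follows with $p:=2^{-M_0}$.
\end{proof}

\section{A criterion for the existence of long dislocations}
\label{S.crit}

In this section we apply Theorem~\ref{T.top} to Gaussian fields. Wave packets are not compactly supported, so we must check that the nodal set is stable under truncation. For a $C^1$ function $u$, set
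\[
s(u,x):=\min_{\te}\big|\Real\big(e^{i\te}\nabla u(x)\big)\big|\,,\qquad\mu(u,x):=\max\{|u(x)|,s(u,x)\}\,.
\]
The number $s(u,x)$ is the least singular value of $du(x):\RR^3\to\RR^2$. When it is positive, $du$ has the right inverse $(du)^+:=du^T(du\,du^T)^{-1}$, of norm $1/s(u,x)$.

\begin{lemma}\label{L.margin}
Let $u$ be a smooth Gaussian field on a cube $Q$ such that the covariance matrix of $(u(x),\nabla u(x))$ is at least $c_0I$ for all $x\in Q$, with $c_0>0$. Then, for $0<\tau<1$,
\[
\PP\Big(\min_{x\in Q}\mu(u,x)<\tau\Big)\leq C\big(1+\EE\|u\|_{C^2(Q)}\big)\,\tau^{1/5}\,,
\]
where $C$ depends only on $Q$ and $c_0$.
\end{lemma}

\begin{proof}
For each $(x,\te)\in Q\times[0,2\pi]$, the vector $Y(x,\te):=(u(x),\Real(e^{i\te}\nabla u(x)))\in\RR^5$ has a density bounded by~$C$. So the expected measure of the set $\{|Y|<3\tau\}$ is at most~$C\tau^5$. If $\|u\|_{C^2(Q)}\leq\tau^{-1/5}$ and $\mu(u,x)<\tau$ at some point, then $Y$ is $C\tau^{-1/5}$-Lipschitz and $|Y|<2\tau$ somewhere, so this set has measure at least $c\tau^{24/5}$. It remains to apply Markov's inequality to this measure and to $\|u\|_{C^2(Q)}$.
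\end{proof}

Letting $\tau\to0$, we see that 0 is almost surely a regular value of~$u$. In the following criterion, the large parameter~$n$ need not be an integer.

\begin{theorem}\label{T.crit}
Let $u_n$ be smooth Gaussian fields on a cube~$Q$. Suppose that, for all large~$n$ and uniformly in $x\in Q$:
\begin{enumerate}
\item The covariance matrix of $(u_n(x),\nabla u_n(x))$ is at least $c_0I$, with $c_0>0$, and $\EE|\pd^\al u_n(x)|^2\leq Cn^{2|\al|}$ for $|\al|\leq4$.
\item The field $u_n$ has the law of a finite sum of independent smooth Gaussian fields $u_{n,j}$, and there are tame curves $\Ga_{n,j}$ such that
\[
\sum_{j:\ \dist(x,\Ga_{n,j})>n^{-1/3}}\EE|u_{n,j}(x)|^2=O(n^{-\infty})\,.
\]
\end{enumerate}
Then there is $c>0$ such that $\PP(\cD(u_n,Q)<\ep)\leq2e^{-c/\ep^2}+O(n^{-\infty})$, uniformly in $\ep>0$.
\end{theorem}

\begin{proof}
We drop the index $n$ and assume that $u=\sum_ju_j$. Let $\ell$ be the side of~$Q$. It suffices to consider large~$n$ and
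\[
n^{-1/4}\leq\ep\leq\ell/(4k)\,.
\]
Indeed, smaller values of $\ep$ follow by monotonicity, and for larger ones the bound is trivial if $c$ is small.

We begin by truncating the packets. Take smooth functions $0\leq\chi_j\leq1$, equal to~1 within distance $n^{-1/3}$ of~$\Ga_j$ and supported within distance $3n^{-1/3}\leq\ep$ of it, with $|\pd^\al\chi_j|\leq C_\al n^{|\al|/3}$. Set $v:=\sum_j\chi_ju_j$. By independence and the hypotheses, $\EE\|u-v\|_{L^2(Q)}^2=O(n^{-\infty})$ and
\[
\EE\|u-v\|_{H^2(Q)}^2\leq Cn^{4/3}\sum_j\EE\|u_j\|^2_{H^2(Q)}=Cn^{4/3}\,\EE\|u\|_{H^2(Q)}^2\leq Cn^6\,.
\]
The interpolation inequality $\|f\|_{C^0}\leq C\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}$ then gives
\begin{equation}\label{E.trunc}
\EE\|u-v\|_{C^0(Q)}^2=O(n^{-\infty})\,.
\end{equation}

Next we find a long dislocation of $v$. Let $Q'$ be the cube concentric with $Q$ of side~$\ell/2$. It contains an $m\times m\times m$ array of cubes $Q^i$ of side $2k\ep$, where $m:=\lfloor\ell/(4k\ep)\rfloor\geq\ell/(8k\ep)$. Let $A_i$ be the event $\cD(v,Q^i)<2\ep$. The field $\sum_j\si_j\chi_ju_j$ has the law of~$v$ for every choice of signs. Hence Theorem~\ref{T.top}, rescaled by the factor~$2\ep$, shows that
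\[
\PP(A_i)\leq1-p\,.
\]
The event $A_i$ depends only on those $u_j$ for which the support of $\chi_j$ meets~$Q^i$. By~\eqref{E.count}, rescaled by the factor $2k\ep$, each $u_j$ is involved in at most $C_0m$ of these events. Finner's inequality~\cite{Fi} asserts that, if events $A_i$ are determined by subfamilies of a family of independent random variables and each variable belongs to at most $d$ subfamilies, then $\PP(\bigcap A_i)\leq\prod\PP(A_i)^{1/d}$. Therefore
\begin{equation}\label{E.Finner}
\PP\big(\cD(v,Q')<2\ep\big)\leq(1-p)^{m^3/(C_0m)}\leq e^{-c/\ep^2}\,.
\end{equation}

Finally we return to $u$. Given $N$, let $\tau:=n^{-5(N+4)}$. The Sobolev embedding gives $\EE\|u\|_{C^2(Q)}\leq Cn^4$. By Lemma~\ref{L.margin}, \eqref{E.trunc} and~\eqref{E.Finner}, outside an event of probability at most $e^{-c/\ep^2}+C_Nn^{-N}$ we have $\mu(u,\cdot)\geq\tau$ on~$Q$, and there is a compact connected set $\ga\subset Q'$ of diameter at least $2\ep$ on which $|u|\leq\tau^2$.

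Consider the flow of the vector field $-(du)^+u$, which is smooth in the region $\{|u|<\tau\}$. Along a trajectory $x(t)$ starting on~$\ga$ one has
\[
u(x(t))=e^{-t}u(x(0))\,,\qquad|\dot x(t)|\leq\tau e^{-t}\,.
\]
So these trajectories stay in the interior of~$Q$, exist for all $t>0$, and converge uniformly to zeros of~$u$. The limit map is continuous and moves points by at most~$\tau$. The image of $\ga$ is thus a connected subset of $u^{-1}(0)\cap Q$ of diameter at least $2\ep-2\tau\geq\ep$.
\end{proof}

\section{Eigenfunctions with dislocations of macroscopic size}
\label{S.main}

We are now in a position to prove the first three theorems of the Introduction.

\begin{proof}[Proof of Theorem~\ref{T.main}]
The covariance matrix of $(F,\nabla F)$ at a point is diagonal, with entries $1,\frac13,\frac13,\frac13$. By Proposition~\ref{P.local}, the field $u_n(x)=c_n\psi_n(n^2x)$ satisfies hypothesis~(1) of Theorem~\ref{T.crit}, and Proposition~\ref{P.packets} gives hypothesis~(2). Since $\cD(\psi_n,n^2Q)=n^2\cD(u_n,Q)$, the theorem follows.
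\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.links}]
By \cite[Lemma 2.2]{JEMS}, there are a finite sum $\vp=\sum c_{lm}j_l(r)Y_{lm}$ of spherical Bessel functions times spherical harmonics, a radius~$T$ and $\de>0$ with the following property. For every $f$ in
\[
\cU:=\{f:\|f-\vp\|_{C^1(\overline{B_T})}<\de\}\,,
\]
some union of components of $f^{-1}(0)$ contained in $\overline{B_T}$ is the image of~$L$ under a diffeomorphism of~$\RR^3$. We can write $F=\sqrt{4\pi}\sum a_{lm}j_l(r)Y_{lm}$ with independent standard Gaussians~$a_{lm}$, and the series converges in $C^1(\overline{B_T})$ in probability. Splitting it into a long finite sum and an independent small tail, we find that $p_0:=\PP(F\in\cU)>0$.

Call a function $f$ {\em rich}\/ if $f(3Tw+\cdot)\in\cU$ for more than $p_0M^3/2$ points $w\in\{1,\dots,M\}^3$. This is an open condition in~$C^1_{\rm loc}$. The field $F$ is mixing because its covariance tends to zero. So, given $\eta>0$, the ergodic theorem provides $M$ such that $F$ is rich with probability greater than $1-\eta$. By Proposition~\ref{P.local}, the same is true of $U_{n,x}$ for all large~$n$ and all $x\in Q$.

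The richness of $U_{n,x}$ involves the values of $u_n$ in a ball of radius $CM/n$ around~$x$. For large~$n$ we can place at least $c_1n^3/M^3$ disjoint balls of this kind in~$Q$, with $c_1$ independent of~$M$. By Markov's inequality, with probability at least $1-2\eta$ half of them or more correspond to rich functions. This gives at least $c_1p_0n^3/4$ copies of~$L$ in disjoint balls. As $\eta$ is arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Berry}]
We apply Theorem~\ref{T.crit} with $n=R$ and $Q=[0,1]^3$ to the fields $F(Rx)$ and $G(Rx)$. Hypothesis~(1) is clear by stationarity.

To check (2) for $F$ we use the standard wave packets of Fourier restriction theory. The covariance of $F(Rx)$ is $\frac1{4\pi}\int_{\SS^2}e^{iR(x-y)\cdot\xi}d\xi$. Let $\de:=R^{-1/2}$ and take a partition of unity $\sum_\te\beta_\te^2=1$ on~$\SS^2$, indexed by $O(R)$ points~$\te$, where $\beta_\te$ is supported in the cap of radius $\de$ around~$\te$ and has derivatives of order~$j$ bounded by~$C_j\de^{-j}$. Parametrize this cap by
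\[
\xi(\eta):=\de\eta+(1-\de^2|\eta|^2)^{1/2}\,\te\,,\qquad\eta\in\te^\perp\cong\RR^2\,,\quad|\eta|\leq1\,.
\]
Its contribution to the covariance is $\de^2\int b_\te(\eta)^2e^{iR(x-y)\cdot\xi(\eta)}d\eta$, where the functions $b_\te$ are supported in the unit disk and bounded in~$C^\infty$. By Parseval's identity on $[-\pi,\pi]^2$, this equals $\sum_{w\in\ZZ^2}e_{\te w}(x)\overline{e_{\te w}(y)}$ with
\[
e_{\te w}(x):=\frac\de{2\pi}\int b_\te(\eta)\,e^{iRx\cdot\xi(\eta)-iw\cdot\eta}\,d\eta\,.
\]
Hence $F(Rx)$ has the law of $\sum a_{\te w}e_{\te w}(x)$ with independent standard Gaussian coefficients. The same identity shows that the series converges in mean square in every Sobolev space on~$Q$.

Let $x'$ be the projection of $x\in Q$ on $\te^\perp$. The phase in the last integral is $(R^{1/2}x'-w)\cdot\eta$ plus a function whose $\eta$-derivatives of positive order are uniformly bounded. Integration by parts gives
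\[
|e_{\te w}(x)|\leq C_N\,\de\,\big(1+R^{1/2}\dist(x,\Ga_{\te w})\big)^{-N}\,,
\]
where $\Ga_{\te w}$ is the straight line through $\de w$ with direction~$\te$. This proves~(2), once we collect all the terms with $|w|>R$ in a single summand and assign to it any line far from~$Q$.

For $G$, we have $G=q*W$ with $q(x):=(2/\pi)^{3/4}e^{-|x|^2}$ and $W$ a complex white noise. Decompose $W$ into its restrictions to the unit cells $w+[0,1)^3$, $w\in\ZZ^3$, and assign to each summand the point $w/R$. Collecting the terms with $|w|>3R$ as before, we obtain~(2) from the decay of~$q$.

It remains to bound the probability $\pi(r,R)$ of an arc from $B_r$ to~$\pd B_R$. By what we have just proved, there is $C$ such that, for $R\geq R_0$, the cube $[0,CR]^3$ contains a nodal arc of diameter at least $3R$ with probability at least~$\frac12$. Cover this cube by at most $C'(R/r)^3$ balls $B(y,r)$. Such an arc meets at least $R/r$ of them, and for each of these it also meets $\pd B(y,R)$. By stationarity,
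\[
C'(R/r)^3\,\pi(r,R)\geq R/(2r)\,.
\]
For $R<R_0$ it suffices to note that $\pi(r,R)\geq\pi(1,R_0)>0$.
\end{proof}

\section{Knots in long dislocations}
\label{S.knots}

This section contains the proof of Theorem~\ref{T.knots}. We will show that a long arc without knots can be tied in very many ways, each at a bounded cost. First we need many points at which the whole nodal set tolerates a rapidly decaying perturbation. Given $C_1$, say that $y_0\in\RR^3$ is {\em regular}\/ if
\[
\mu(G,y)\geq C_1^{-1}e^{-|y-y_0|}\qquad\text{for all }y\in\RR^3
\]
and $\|G\|_{C^2(B(w,2))}\leq C_1$ for all $w\in\ZZ^3$ with $|w-y_0|\leq1$. Here the $C^2$ norm is the supremum of $|f|+|\nabla f|+|\nabla^2f|$.

\begin{lemma}\label{L.regular}
There is $C_1$ such that, with probability $1-O(R^{-\infty})$, every arc in $\overline{B_R}$ of diameter at least $\sqrt R$ contains a regular point.
\end{lemma}

\begin{proof}
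Let $\rho_0$ be a large integer. For $w\in\ZZ^3$ and integers $\rho\geq\rho_0$, set $G_{w,\rho}:=q*(W1_{B(w,\rho)})$. Call the ball $B(w,2\rho)$ {\em bad}\/ unless, on $B(w,2)$,
\[
\mu(G_{w,\rho},\cdot)\geq2e^{-\rho}\,,\qquad\|G_{w,\rho}\|_{C^2}\leq e^\rho\,,\qquad\|G_{w,\rho+1}-G_{w,\rho}\|_{C^2}\leq e^{-2\rho}\,.
\]
This event depends only on the noise in $B(w,2\rho)$. By Lemma~\ref{L.margin}, Markov's inequality and the Gaussian decay of~$q$, its probability is at most $Ce^{-\rho/5}$, with $C$ independent of~$\rho_0$.

Suppose that $y_0$ lies in no bad ball. Given $y$, take $w\in\ZZ^3$ with $|w-y|\leq1$ and let $\rho:=\rho_0+\lceil|y-y_0|\rceil$. The balls $B(w,2\rho')$ with $\rho'\geq\rho$ contain~$y_0$, so none of them is bad. Hence $\|G-G_{w,\rho}\|_{C^2(B(w,2))}\leq e^{-\rho}$, which gives $\mu(G,y)\geq e^{-\rho}$ and $\|G\|_{C^2(B(w,2))}\leq2e^\rho$. Thus $y_0$ is regular with $C_1:=e^{\rho_0+1}$.

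If an arc as in the statement has no regular points, it is covered by finitely many bad balls. By Vitali's lemma, there is a disjoint subfamily whose triples cover it. So there are disjoint bad balls $B(w_i,2\rho_i)$, $1\leq i\leq I$, with
\[
|w_1|\leq R+6\rho_1\,,\qquad|w_{i+1}-w_i|\leq6(\rho_i+\rho_{i+1})\,,\qquad12\sum_i\rho_i\geq\sqrt R\,.
\]
For given radii there are at most $R^3\prod_iC\rho_i^6$ choices of the centers, and disjoint balls are bad independently. The probability of such a chain is therefore at most
\[
R^3e^{-\sqrt R/120}\sum_{I\geq1}\Big(\sum_{\rho\geq\rho_0}C\rho^6e^{-\rho/10}\Big)^I\,,
\]
which is $O(R^{-\infty})$ if $\rho_0$ is large.
\end{proof}

\begin{lemma}\label{L.tie}
There are $c_1>0$, finitely many closed solid ellipsoids $P_1,\dots,P_J$ of diameter less than~$\frac1{10}$, and smooth functions $h_j$ supported in the interior of~$P_j$, with the following properties:
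\begin{enumerate}
\item Let $y_0$ be a regular zero of~$G$, let $w\in\ZZ^3$ with $|w-y_0|\leq1$, and set $f:=G(w+\cdot)$. Then for some $j$ the set $f^{-1}(0)\cap P_j$ is a single arc through $y_0-w$, the ellipsoid $P_j$ is a $K$-ball of $f+h_j$, and $\mu(f+h_j,\cdot)\geq c_1$ on~$P_j$.
\item For any $\eta>0$ there are finite linear combinations $\tilde h_j$ of translates of $e^{-|x|^2/2}$ such that $|h_j-\tilde h_j|+|\nabla(h_j-\tilde h_j)|\leq\eta\, e^{-2|x|}$ on~$\RR^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tie the knot $K$ on the $x_3$-axis inside $B_{1/4}$. As in Lemma~\ref{L.factor}, the triviality of complex line bundles on~$\RR^3$ shows that this curve is the transverse zero set of a smooth function $f_K$ that equals $x_1+ix_2$ outside~$B_{1/2}$.

By the Arzel\`a--Ascoli theorem, the pairs $(f,y_0-w)$ in~(1) lie in a deterministic compact set $\cK\subset C^1(\overline{B_2})\times\overline{B_1}$ of pairs $(f,y)$ with $f(y)=0$ and $s(f,y)>0$. For such a pair, choose an invertible matrix~$A$ with $df(y)Ax=x_1+ix_2$. Then $f(y+rAx)/r\to x_1+ix_2$ in $C^1(\overline{B_1})$ as $r\to0$. For small~$r$, the ellipsoid $P:=y+rA\overline{B_1}$ and the function defined by
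\[
h(y+rAx):=r\,\big(f_K(x)-x_1-ix_2\big)
\]
satisfy the conclusion of~(1) with some positive constant. By the stability of transverse zero sets, they also do for all the pairs near $(f,y)$. A finite cover of~$\cK$ gives~(1).

For (2), consider the Banach space of $C^1$ functions with $e^{2|x|}(|f|+|\nabla f|)\to0$ at infinity, and let $T$ be a continuous functional that annihilates all the translates of the Gaussian. The entire function $y\mapsto T(e^{-|x|^2/2+x\cdot y})$ vanishes on~$\RR^3$, hence on~$i\RR^3$. So the distribution $e^{-|x|^2/2}\,T$ has zero Fourier transform, and $T(h_j)=0$. The claim follows from the Hahn--Banach theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.knots}]
Fix an integer $N$, on which the constants below may depend, and take the functions $\tilde h_j$ for a small $\eta=\eta(N)$. Let $S$ range over the $N$-element subsets of $\ZZ^3\cap(B_R\backslash B_{10})$ whose points are at mutual distances at least~10. A $K$-ball will be called {\em small}\/ if its diameter is less than~$\frac12$. Let $\mathcal A_S$ be the set of smooth functions that have 0 as a regular value and possess a nodal arc starting in~$B_2$ such that:
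\begin{itemize}
\item[(a)] for each $w\in S$, the arc meets a small $K$-ball contained in $B(w,2)$;
\item[(b)] every small $K$-ball that meets the arc lies in $B(w,2)$ for some $w\in S$.
\end{itemize}

We first claim that
\begin{equation}\label{E.few}
\sum_S\PP(G\in\mathcal A_S)\leq C\,.
\end{equation}
Suppose that $G\in\mathcal A_S\cap\mathcal A_{S'}$, and that the two arcs first reach $\pd B_3$ at the same point and with the same direction. Up to that point they meet no small $K$-balls, and from that point on one of them, say the first, is contained in the other. By (a) and~(b), each point of $S$ is then within distance~4 of a point of~$S'$, and by separation this correspondence is bijective. So the number of sets $S$ with $G\in\mathcal A_S$ is at most $C\,\#(G^{-1}(0)\cap\pd B_3)$. This has finite expectation by the Kac--Rice formula, which proves~\eqref{E.few}.

Let $E$ be the event that the conclusion of Lemma~\ref{L.regular} holds and that there is a nodal arc $\ga\subset\overline{B_R}$ from $B_1$ to $\pd B_R$ meeting no $K$-ball of diameter less than~1. It suffices to bound $\PP(E)$ for large~$R$. The arc $\ga$ crosses at least $\sqrt R/5$ spherical shells of width $\sqrt R$ in $\{R/4\leq|x|\leq3R/4\}$, separated by gaps of the same width. Choose a regular point of $\ga$ in each shell and a nearest lattice point to it. For any set $S=\{w_1,\dots,w_N\}$ of these lattice points, Lemma~\ref{L.tie} provides labels $\mathbf j=(j_1,\dots,j_N)$. Set
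\[
G':=G+\sum_ih_{j_i}(\cdot-w_i)\,,\qquad H_{S,\mathbf j}:=\sum_i\tilde h_{j_i}(\cdot-w_i)\,,\qquad G'':=G+H_{S,\mathbf j}\,.
\]
We claim that $G''\in\mathcal A_S$.

The zero set of $G'$ is obtained from that of $G$ by tying $K$ on~$\ga$ in each ellipsoid $w_i+P_{j_i}$. Call $\ga'$ the resulting arc. By regularity and Lemma~\ref{L.tie}, we have $\mu(G',y)\geq ce^{-|y-w_i|}$ for all $y$ and~$i$, so
\[
|G''-G'|+|\nabla(G''-G')|\leq C\eta\,\mu(G',\cdot)\qquad\text{on }\RR^3\,,
\]
with $C$ independent of $\eta$. If $\eta$ is small, 0 is a regular value of $G_t:=G'+t(G''-G')$ for all $t\in[0,1]$, and the vector field $-(dG_t)^+(G''-G')$ has norm less than $\frac1{10}$ near the set $\{(y,t):G_t(y)=0\}$. Cutting it off away from this set and integrating, we get a diffeomorphism $\Phi$ of $\RR^3$ that moves points by at most $\frac1{10}$ and maps the zero set of $G'$ onto that of~$G''$.

The images of the ellipsoids show that $\Phi(\ga')$ satisfies~(a). If $P$ is a small $K$-ball of $G''$ that meets $\Phi(\ga')$, then $\Phi^{-1}(P)$ is a $K$-ball of~$G'$ of diameter less than $\frac7{10}$ that meets~$\ga'$. By the choice of~$\ga$ it must meet one of the ellipsoids, and then $P\subset B(w_i,2)$ for the corresponding~$i$. This proves~(b), and hence the claim.

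On the event $E$ there are thus at least $cR^{N/2}$ pairs $(S,\mathbf j)$ with $G+H_{S,\mathbf j}\in\mathcal A_S$. Each $H_{S,\mathbf j}$ is a deterministic combination of translates of the covariance of~$G$, and its Cameron--Martin norm is bounded independently of $S$, $\mathbf j$ and~$R$. The Cameron--Martin formula and H\"older's inequality then give
\[
\PP(G+H_{S,\mathbf j}\in\mathcal A_S)\leq C\,\PP(G\in\mathcal A_S)^{11/12}\,.
\]
There are at most $CR^{3N}$ sets $S$ and $J^N$ labels. Using H\"older's inequality again and~\eqref{E.few}, we conclude that
\[
cR^{N/2}\,\PP(E)\leq C\sum_S\PP(G\in\mathcal A_S)^{11/12}\leq CR^{N/4}\,.
\]
Hence $\PP(E)\leq CR^{-N/4}$, and the theorem follows because $N$ is arbitrary.
\end{proof}

\begin{remark}
Part (2) of Lemma~\ref{L.tie} has no analog for~$F$, since a nonzero solution of the Helmholtz equation cannot decay faster than $1/|x|$. This is why we do not obtain Theorem~\ref{T.knots} for monochromatic waves. The proofs of Theorems~\ref{T.main} and~\ref{T.Berry} avoid the obstruction because they modify the field along entire classical trajectories.
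\end{remark}

\end{document}
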